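\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,parskip,hyperref}

\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Lem}[subsubsection]{Lemma}
\newtheorem{Prop}[subsubsection]{Proposition}
\newtheorem{Cor}[subsubsection]{Corollary}
\newtheorem{MainConj}{Conjecture}
\newtheorem{mainThm}{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[subsubsection]{Definition}
\newtheorem{Rem}[subsubsection]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Qbr}{\breve{\mathbb{Q}}_p}
\newcommand{\Zbr}{\breve{\mathbb{Z}}_p}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\af}{\mathbb{A}_f}
\newcommand{\afp}{\mathbb{A}_f^p}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\bSh}{\mathbf{Sh}}
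\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\Fl}{\mathscr{F}\!\ell}
\newcommand{\HT}{\pi_{\mathrm{HT}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\tX}{\tilde{\mathbb{X}}}
\newcommand{\Dfm}{\mathbf{Def}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\ssc}{\mathrm{sc}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\Acris}{A_{\mathrm{cris}}}
\DeclareMathOperator{\End}{End}
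\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\spe}{sp}

\title{Hecke orbits on Shimura varieties at every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Zariski closures of Hecke orbits on the special fibres of Shimura varieties of Hodge type, for every prime $p$, every parahoric level and every Newton stratum. They are unions of connected components of central leaves, and the Hecke operators at one prime $\ell$ already suffice for this. The only obstruction to the Hecke orbit conjecture of Chai--Oort is a finite group coming from the failure of weak approximation at $p$, and isogeny classes are always dense in their Newton strata. We also deduce the conjecture for Shimura varieties of abelian type at odd primes of good reduction. The proof combines the local monodromy theorem of D'Addezio--van Hoften with a short proof of the rigidity statement that we need and with a maximum principle for the Hodge--Tate period map.
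\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Hecke orbit conjecture}
Let $p$ be a prime and put $k=\overline{\mathbb F}_p$. Let $(G,X)$ be a Shimura datum of Hodge type, let $\mathcal G$ be a parahoric model of $G_{\Qp}$, and let $K=K_pK^p$ with $K_p=\mathcal G(\Z_p)$ and $K^p$ sufficiently small. We write $\Sh_K$ for the fibre over $k$ of the canonical integral model at a place above $p$, see \cite{PR,DHKZa}. A point $x\in\Sh_K(k)$ gives an abelian variety $A_x$ with tensors, and the Frobenius of its Dieudonn\'e module gives an element $b_x\in G(\Qbr)$. Fixing $b_x$ up to $\sigma$-conjugation by $G(\Qbr)$ defines a \emph{Newton stratum}, and fixing it up to $\sigma$-conjugation by $\mathcal G(\Zbr)$ defines a \emph{central leaf}. Oort conjectured the following for Siegel modular varieties. For other Shimura varieties see \cite[Conjecture 3.2]{ChaiICM} and \cite[Question 8.2.1]{KS}.

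\begin{MainConj}\label{Conj}
\textup{(a)} Every prime-to-$p$ Hecke orbit is Zariski dense in its central leaf.

\textup{(b)} Every isogeny class is Zariski dense in its Newton stratum.
\end{MainConj}

In this article we prove (b), and we determine exactly when (a) holds.

\subsubsection{}
Statement (a) is usually divided in two. The continuous part says that the closure of an orbit is a union of components of the leaf, and the discrete part says that the orbit meets every component. For Siegel modular varieties, (a) is due to Chai \cite{Chai95} in the ordinary case and to Chai--Oort in general, see \cite{CO} and the account in \cite[\S1.2]{DvH}.

The strongest earlier result for data of Hodge type is that of D'Addezio and van Hoften \cite[Theorems 8.3.2 and 8.4.1]{DvH}. It builds on van Hoften's work on ordinary points \cite{vH} and on the work of Kret--Shin on the discrete part \cite{KS}, see also \cite{vHX}. It gives (a) and (b) when $p>2$, the group $G_{\Qp}$ is unramified, and $b_x$ is non-basic in every $\Q$-simple factor of $G^\ad$. This leaves open the prime $2$, ramified groups, and the strata that are basic in some factors but not in others. For ramified groups it is pointed out in \cite[\S8.8]{DvH} that the discrete part can fail, because of examples of Oki \cite{Oki}, and the continuous part is expected there to remain true.

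\subsection{Main result}\label{Sec:Main}
Write $G^\ad=G_1\times\cdots\times G_n$ as a product of $\Q$-simple groups. For each $i$ choose a prime $\ell_i\neq p$ and an \emph{isotropic} almost $\Q_{\ell_i}$-simple factor $\mathbf H_i$ of $G_i^\ssc\otimes\Q_{\ell_i}$. The primes need not be distinct. Throughout the article,
\[
H\subseteq G(\afp)\quad\text{is the image of}\quad\prod_i\mathbf H_i(\Q_{\ell_i}).
\]
This is a compactly generated normal subgroup. In the Siegel case it is $\mathrm{Sp}_{2g}(\Ql)$.

Let $\pi_0$ be the set of geometric connected components of the Shimura variety at infinite level, in characteristic zero. It is a torsor under the profinite abelian group $G(\af)/\overline{G(\Q)_+}$. Let $C\subseteq\Sh_K$ be a non-empty central leaf, attached to $b\in G(\Qbr)$. Let $J_b$ be the $\sigma$-centraliser of $b$ and put $\Gamma_b=J_b(\Qp)\cap\mathcal G(\Zbr)$. The group $J_b(\Qp)$ acts on $\pi_0$ through its natural map to $G(\Qp)/G^\ssc(\Qp)$, and the set $\pi_0/\Gamma_bK^p$ is finite.

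\begin{mainThm}\label{Thm:Main}
There is a locally constant surjection
\[
c\colon C\to\pi_0/\Gamma_bK^p,
\]
compatible with the prime-to-$p$ Hecke operators, such that for every $x\in C(k)$ the Zariski closure in $C$ of the $H$-orbit of $x$ is the fibre of $c$ through $x$.
\end{mainThm}

Nothing is assumed here about $p$, $G_{\Qp}$, $\mathcal G$ or $b$. To state the consequences for Conjecture \ref{Conj}, let
\[
\Delta_p(G)=G(\Qp)/\overline{G(\Q)}
\]
be the defect of weak approximation at $p$. It is a finite quotient of $G(\Qp)/G^\ssc(\Qp)$, and it is trivial when $G_{\Qp}$ splits over a cyclic extension, see \cite[\S3]{Sansuc}.

\begin{mainThm}\label{Thm:Consequences}
\textup{(1)} The closures of the prime-to-$p$ Hecke orbits partition $C$ into open and closed subsets. Their number is the order of the cokernel of $\Gamma_b\to\Delta_p(G)$. Thus the continuous part of Conjecture \ref{Conj}\textup{(a)} always holds, and the whole of it holds for $C$ if and only if this map is surjective.

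\textup{(2)} Let $\ell\ne p$ be a prime at which every $G_i$ is isotropic. Then the closure of every $G(\Ql)$-Hecke orbit in $C$ is a union of connected components of $C$.

\textup{(3)} Every isogeny class is Zariski dense in its Newton stratum.
\end{mainThm}

In particular the Hecke orbit conjecture holds for every central leaf at every prime of good reduction, including $p=2$.

\begin{Rem}
Part (2) is proved in \cite[Theorem 8.6.1]{DvH} for proper Shimura varieties, odd primes $p$ of good reduction, and primes $\ell$ at which $G$ is split. Isotropy cannot be dropped: if $G^\ad$ is anisotropic at $\ell$, then the $G(\Ql)$-Hecke orbits are finite.
\end{Rem}

\begin{Rem}
For data of abelian type and $p>2$ we obtain the continuous part at every parahoric level, and the full conjecture at hyperspecial level, see Theorem \ref{Thm:Abelian}. We do not count the orbit closures at the other parahoric levels, and we prove nothing about data that are not of abelian type.
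\end{Rem}

\subsection{Fibres of the Hodge--Tate period map}
We deduce Theorem \ref{Thm:Main} from a statement that does not mention central leaves. It holds at an arbitrary level $K_p$, for the integral model obtained by normalising a Siegel modular variety.

\begin{mainThm}\label{Thm:Fibres}
Let $z$ and $z'$ be $\Cp$-points with good reduction of a Shimura variety of Hodge type at infinite level. Suppose that they lie on the same connected component and have the same Hodge--Tate period. Then the $H$-orbits of their reductions have the same Zariski closure.
\end{mainThm}

\subsection{An overview of the proof}
For the continuous part we follow the strategy of Chai--Oort as it is carried out in \cite{DvH}. A Hecke-stable subvariety $Z$ has large local monodromy, its formal completions are linear because of their Hecke symmetries, and these two facts determine its dimension. We make three changes.

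First, we work inside the deformation space of a $p$-divisible group without additional structure. The singularities of the integral model then play no role, and no deformation theory with tensors is needed. Second, a given point need not have any useful symmetry coming from $H$. We use Chebotarev's theorem at several primes to find a point of $Z$ that has one. Third, we give a short proof of the case of Chai--Oort's rigidity theorem that we need. It uses the fact that $Z$ is defined over a finite field, so that Frobenius provides dilations.

For the discrete part we pass to characteristic zero. Suppose that Theorem \ref{Thm:Fibres} fails for two points with period $y$. The continuous part gives an $H$-stable partition of the fibre above $y$ into two open subsets, and this partition spreads out over a small polydisc around $y$. We prove a maximum principle which forces both pieces to meet the fibre above the Gauss point of the polydisc. The Gauss point is basic, so its fibre is a homogeneous space. Strong approximation then gives a contradiction. This argument uses neither a trace formula nor toroidal compactifications.

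\subsection{Structure of the article}
Section \ref{Sec:Prelim} collects what we need about integral models, period maps and Igusa varieties. Section \ref{Sec:Rigidity} proves the rigidity theorem, and Section \ref{Sec:Monodromy} uses it to prove the continuous part. Section \ref{Sec:Basic} is about the basic locus. We prove Theorem \ref{Thm:Fibres} in Section \ref{Sec:Fibres}, and the remaining theorems in Section \ref{Sec:Final}.

\section{Preliminaries}\label{Sec:Prelim}
We fix an isomorphism $\mathbb C\simeq\Cp$ inducing the chosen place of the reflex field. We also fix a Hodge embedding $G\subseteq\mathrm{GSp}(V)$ and tensors in $V^\otimes$ with stabiliser $G$. We write $Z_G$ for the centre of $G$ and $E$ for the centre of the algebra $\End_G(V)$. The letter $F$, when it denotes a field, is a complete algebraically closed extension of $\Cp$.

\subsection{Integral models}\label{Sec:Models}
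Let $K=K_pK^p$ be any compact open subgroup, with $K^p$ sufficiently small, that stabilises a lattice in $V$ which is self-dual up to a scalar. The Shimura variety $\bSh_K$ maps to a Siegel modular scheme $\mathcal A_g$ with level structure prime to $p$. Let $\mathscr S_K$ be the normalisation of $\mathcal A_g$ in $\bSh_K$, let $A$ be the abelian scheme over it, and let $\Sh_K$ be its fibre over $k$. The algebra $E$ acts on $A$ up to isogeny. The canonical models at parahoric level are of this form for a suitable Hodge embedding, by their construction in \cite{PR,DHKZa} and Zarhin's trick.

The limit $\Sh_{K_p}$ over all $K^p$ is a pro-\'etale $K^p$-torsor over $\Sh_K$, with a right action of $G(\afp)$. A subset $Z\subseteq\Sh_K$ is \emph{$H$-stable} if its inverse image $\tilde Z\subseteq\Sh_{K_p}$ is. The \emph{$H$-orbit} of $x$ is the image of $\tilde xH$ for any lift $\tilde x$. Hecke correspondences are finite \'etale. Hence if a subvariety is $H$-stable, then so are its closure, its smooth locus, and the union of its irreducible components of a given dimension.

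The tensors have \'etale realisations, and crystalline realisations in the convergent $F$-isocrystal of $A$, see \cite[\S1.3 and Appendix A]{KMS}. Two points are \emph{isogenous} if their abelian varieties are related by a quasi-isogeny respecting all of these. We write $\nu_x$ for the Newton cocharacter of $b_x$, and $2\rho$ for the sum of the positive roots in a system for which it is dominant.

A \emph{naive leaf} $L\subseteq\Sh_K$ is the locus where $A[p^\infty]$ is geometrically isomorphic to a given $p$-divisible group. It is locally closed by \cite[Theorem 2.2]{Oort}, and it is $H$-stable. The conjugacy class of $\nu_x$ is locally constant on $L$, by \cite[Theorem 3.6]{RR} and the constancy of the Newton polygon.

\subsection{Tate's theorem}
For $x\in\Sh_K(k)$ let $I_x$ be the $\Q$-group of tensor-preserving self-quasi-isogenies of $A_x$. It contains $Z_G$, and $(I_x/Z_G)(\R)$ is compact. Let $\pi_x\in I_x(\Q)$ be the Frobenius relative to a sufficiently large finite field.

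\begin{Thm}[{\cite[Theorem 6]{KMS}}]\label{Thm:Tate}
The group $I_x$ is connected reductive, of the same rank as $G$. For $\ell\neq p$ a lift $\tilde x$ identifies $I_{x,\Ql}$ with the centraliser of $\pi_x$ in $G_{\Ql}$. The group $I_{x,\Qp}$ is the centraliser of $\pi_x$ in $J_{b_x}$.
\end{Thm}

For every prime $\ell$, including $p$, we thus get an embedding $j_\ell$ of $I_x$ into $G$ over an algebraically closed extension of $\Ql$, well defined up to conjugation. We will also use that $I_x$ has a maximal torus with prescribed conjugacy classes at finitely many primes, see \cite[\S7.1]{PlR}.

\subsection{Abelianisation}\label{Sec:Ab}
We use the abelian cohomology groups $H^i_\ab$ of \cite{Borovoi}, which do not change under inner twisting. For every prime $\ell$ we have $H^0_\ab(\Ql,G)=G(\Ql)/G^\ssc(\Ql)$, and we call this group $G(\Ql)^\ab$.

Choose a $z$-extension $1\to N\to\tilde G\to G_{\Qp}\to1$ and put $\tilde T=\tilde G/G^\ssc$. Then $G(\Qp)^\ab=\tilde T(\Qp)/N(\Qp)$. For a lift $\tilde b$ of $b$, the map $J_{\tilde b}\to\tilde T$ induces a map
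\[
J_b(\Qp)\to G(\Qp)^\ab,\qquad j\mapsto j^\ab .
\]
This map is surjective. Indeed, the kernel of $J_{\tilde b}\to\tilde T$ is an inner form of a Levi subgroup of a simply connected group. Its fundamental group is a permutation module, so its $H^1$ vanishes.

\subsection{The Hodge--Tate period map}\label{Sec:HT}
Let $\cS\subseteq\cS^*$ be the inverse limits, over all levels, of the Berkovich spaces of $\bSh_{K,\Cp}$ and of its minimal compactification $\bSh_{K,\Cp}^*$. The space $\cS^*$ is compact Hausdorff, and its connected components are indexed by $\pi_0$.

Let $\cS^\circ\subseteq\cS$ be the compact subset where $A$ has good reduction. By the N\'eron--Ogg--Shafarevich criterion it is independent of the Hodge embedding, and it is compatible with pullback along morphisms of data of Hodge type that are isomorphisms on adjoint groups. There is a reduction map $\spe\colon\cS^\circ\to\Sh_K$, under which closed subsets have open inverse images.

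The Hodge--Tate filtration $\operatorname{Lie}A_z(1)\subseteq V\otimes F$ defines a continuous map $\HT\colon\cS^*\to\Fl$, which is $G(\afp)$-invariant and $G(\Qp)$-equivariant. Here $\Fl$ is a closed $G$-orbit of dimension $d=\dim X$ in the Lagrangian Grassmannian of $V_{\Cp}$, see \cite[Theorem 2.1.3]{CS}. The following facts are \cite[Theorem 3.3.18]{Scholze}, pulled back along the finite maps to the Siegel tower.
\begin{itemize}
\item[--] The Hodge line bundle $\omega$ is the pullback under $\HT$ of the Pl\"ucker line bundle.
\item[--] The Grassmannian is covered by standard charts, which are closed unit polydiscs. The inverse image of a chart comes from an affinoid domain at finite level. Functions on the chart pull back to uniform limits of functions of finite level, and likewise for sections of $\omega$.
\end{itemize}

\subsection{Igusa varieties}\label{Sec:Igusa}
In this subsection $K_p$ is parahoric, $\mathscr S_K$ is the canonical model, and $C$ is a non-empty central leaf attached to $b$. It is closed in its Newton stratum. The Igusa variety $\Ig^b$ is a pro-\'etale $\Gamma_b\times K^p$-torsor over the perfection of $C$. Put $\mathbb G_b=J_b(\Qp)\times G(\afp)$.

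Let $\cM_b$ be the local Shimura variety at infinite level over $\Cp$, with its left action of $J_b(\Qp)$ and its right action of $G(\Qp)$. It is a $G(\Qp)$-torsor over the admissible locus $\mathcal F^a$ in the $d$-dimensional flag variety $\mathcal F$ of Hodge filtrations. It is also a torsor over the Newton stratum $\Fl^{[b]}\subseteq\Fl$, under the automorphism group $\tilde G_b$ of the $G$-bundle attached to $b$ on the Fargues--Fontaine curve. We use the fibre product formula of Daniels--van Hoften--Kim--Zhang in the following form.

\begin{Thm}[{\cite[Theorems I and VII, and \S4]{DHKZb}}]\label{Thm:Igusa}
\textup{(1)} The group $\mathbb G_b$ acts continuously on $\Ig^b$. The isogeny class of any point $x$ in the Newton stratum of $b$ meets $C$, and its inverse image in $\Ig^b(k)$ is a single orbit $I_x(\Q)\backslash\mathbb G_b$.

\textup{(2)} There is a $G(\afp)\times G(\Qp)$-equivariant morphism $\Theta$ from $\Ig^{b,\diamond}\times\cM_b$ to the good reduction locus at infinite level, with $\Theta(\xi j,m)=\Theta(\xi,jm)$ for $j\in J_b(\Qp)$. For $m\in\cM_b(F)$, the map $\Theta(-,m)$ is a bijection from $\Ig^b(\mathcal O_{F^\flat})$ to the set of $F$-points with good reduction that have the same Hodge--Tate period as $m$.

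\textup{(3)} For $\xi\in\Ig^b(k)$, the map $\Theta(\xi,-)$ comes from the Rapoport--Zink uniformisation of the isogeny class. In particular, if $m_0\in\cM_b(\Cp)$ specialises to the base point, then $\Theta(\xi,m_0)$ reduces to the image of $\xi$ in $C$.
\end{Thm}

Such a point $m_0$ exists because $\mathscr S_K$ is flat. For $m\in\cM_b(F)$ and $\xi\in\Ig^b(k)$, let $c_m(\xi)\in\pi_0$ be the component of $\Theta(\xi,m)$.

\begin{Lem}\label{Lem:Components}
The map $c_m\colon\Ig^b(k)\to\pi_0$ is Zariski continuous and $\mathbb G_b$-equivariant, and $\mathbb G_b$ acts transitively on $\pi_0$.
\end{Lem}

\begin{proof}
Continuity holds because the open and closed subsets of $\Ig^{b,\diamond}\times\operatorname{Spd}F$ come from $\Ig^b$. Transitivity follows from the surjectivity in Section \ref{Sec:Ab}. It remains to prove equivariance for $J_b(\Qp)$.

Lift the local Shimura datum to $\tilde G$. Then $\cM_b=\cM_{\tilde b}/N(\Qp)$, and $\cM_{\tilde b}$ maps to the local Shimura variety of $\tilde T$, which is a $\tilde T(\Qp)$-torsor. We obtain a continuous map $\det\colon|\cM_b|\to G(\Qp)^\ab$ with $\det(jmg)=j^\ab\det(m)g^\ab$. For fixed $\xi$, the map $m\mapsto c_m(\xi)\det(m)^{-1}$ is continuous and $G(\Qp)$-invariant. It factors through $\mathcal F^a$, which is connected by \cite{GL}, so it is constant. Therefore $c_m(\xi j)=c_{jm}(\xi)=c_m(\xi)j^\ab$.
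\end{proof}

\section{Rigidity}\label{Sec:Rigidity}
The goal of this section is Theorem \ref{Thm:Rigidity}. It computes the dimension of a formal subvariety of a leaf from its monodromy group, provided that the subvariety has one sufficiently regular symmetry. No Shimura variety appears, and $p$ is arbitrary.

\subsection{Set-up}
Let $Y$ be a $p$-divisible group over $\Fq$, with Frobenius endomorphism $\pi$. Let $D$ be the covariant rational Dieudonn\'e module of $Y_k$, normalised as in \cite[\S2.3]{DvH}, and let $\fn\subseteq\End(D)$ be the part of negative slope. A sub-$F$-isocrystal $\fa\subseteq\fn$ is the rational Dieudonn\'e module of a connected $p$-divisible group $\XX(\fa)$, whose universal cover we denote by $\tX(\fa)$. We recall the following from \cite[\S\S2.3, 4.1 and 5.4.6]{DvH}.
\begin{itemize}
\item[--] We have $\tX(\fa)\simeq\Spf k[[s_1^{1/p^\infty},\dots,s_r^{1/p^\infty}]]$ with $r=\dim\XX(\fa)$. This functor is insensitive to nilpotent thickenings. Its value on a quasi-regular semiperfect ring $R$ is $(\fa\otimes\Acris(R))^{\varphi=1}$.
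\item[--] The functor $\tX(\fn)$ consists of the quasi-endomorphisms of $Y$ that vanish on the reduced subscheme. The exponential identifies it with the group $\cU$ of self-quasi-isogenies that are the identity there.
\item[--] The group $\cU$ acts on the deformation space $\Dfm(Y)=\Spf\Fq[[y_1,\dots,y_N]]$. We write $o\colon\cU\to\Dfm(Y)$ for the orbit map of the origin. It is defined over $\Fq$, and the stabiliser of the origin consists of the automorphisms of $Y$ in $\cU$.
\end{itemize}

Let $\hat Z\subseteq\Dfm(Y)_k$ be a formally smooth closed formal subscheme defined over $\Fq$. We choose the coordinates so that it is given by $y_{e+1}=\dots=y_N=0$. Then $\hat Z=\Spf B$ with $B=k[[t_1,\dots,t_e]]$, where $t_i$ is the restriction of $y_i$. Let $\mathcal Y$ be the universal $p$-divisible group over $\Spec B$. \emph{We assume that the geometric generic fibre of $\mathcal Y$ is isomorphic to a base change of $Y$.}

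\begin{Lem}\label{Lem:Trivialisation}
There is an isomorphism $\mathcal Y_{B^\perf}\simeq Y_{B^\perf}$ that is the identity at the closed point.
\end{Lem}

\begin{proof}
The Newton polygon of $\mathcal Y$ is constant, so there is a quasi-isogeny between the two groups by \cite[Theorem 2.1, Proposition 1.3 and Corollary 1.10]{OZ}. The group $Y_k$ acquires no new endomorphisms over a field extension. After composing with a self-quasi-isogeny of $Y_k$, we may therefore assume that the quasi-isogeny is an isomorphism at the generic point. It is then an isomorphism everywhere by \cite[Proposition 2.9]{RZ}. Finally we adjust it by an element of $\Aut(Y_k)$.
\end{proof}

Put $\tilde B=k[[t_1^{1/p^\infty},\dots,t_e^{1/p^\infty}]]$ and $\cW=\Spf\tilde B$. Comparing this isomorphism with the tautological quasi-isogeny over $\hat Z$ gives a morphism $\cW\to\cU$, whose composite with $o$ is the natural map $\cW\to\hat Z$. On rings of functions it has the section $t_i^{1/p^m}\mapsto o^*(y_i)^{1/p^m}$. It is thus a closed immersion, and we view $\cW$ as a formal subscheme of $\cU$.

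\subsection{Local monodromy}
Let $\fu$ be the Lie algebra of the monodromy group of the isocrystal of $\mathcal Y$ over $\Spec B$. This group is unipotent and $\fu$ is an $F$-stable Lie subalgebra of $\fn$, see \cite[\S5.5]{DvH}. The two implications of the next lemma are versions of \cite[Theorem 6.1.1]{DvH} and of a theorem of Grammatica \cite[Theorem 1.1]{Grammatica}. Both are proved there by prismatisation. We give a direct proof of the form that we need.

\begin{Lem}\label{Lem:LocalMonodromy}
Let $\fa\subseteq\fn$ be an $F$-stable Lie subalgebra. Then $\cW\subseteq\exp\tX(\fa)$ if and only if $\fu\subseteq\fa$.
\end{Lem}

\begin{proof}
Put $\bar B=\tilde B/(t_1,\dots,t_e)$, and let $g$ be the automorphism of $D\otimes\Acris(\bar B)$ given by the tautological point of $\cW(\bar B)$. A unipotent subgroup of $\mathrm{GL}(D)$ is the stabiliser of the tensors that it fixes. Hence $\cW\subseteq\exp\tX(\fa)$ if and only if $g$ fixes all tensors fixed by $\exp\fa$. It is therefore enough to show that $g$ fixes a tensor $v\in D^\otimes$ if and only if $v$ extends to a horizontal section over $\Spec B$.

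Let $M$ be the value of the relevant tensor construction of the isocrystal on $\Lambda=\Zbr[[t_1,\dots,t_e]]$. It is a free $\Lambda[1/p]$-module. Let $\Lambda^{\mathrm{pd}}$ be the $p$-completed divided power envelope of $(t_1,\dots,t_e)$, and map $\Lambda$ to $W(B^\perf)$ by $t_i\mapsto[t_i]$. Both $\Lambda^{\mathrm{pd}}$ and $W(B^\perf)$ map to $\Acris(\bar B)$. Lemma \ref{Lem:Trivialisation} extends $v$ to an element $v_1\in M\otimes W(B^\perf)$, and the connection extends it to a horizontal element $v_2\in M\otimes\Lambda^{\mathrm{pd}}$. By construction, $g$ fixes $v$ if and only if $v_1=v_2$ in $M\otimes\Acris(\bar B)$.

Suppose that $v_2\in M$. The horizontal elements of $M$ form an $F$-isocrystal over $k$. A Frobenius-equivariant map from it to $D^\otimes\otimes W(B^\perf)$ has image in $D^\otimes$, as one sees by applying the Dieudonn\'e--Manin theorem at the geometric generic point. Hence $v_2=v_1$.

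Conversely, suppose that $v_1=v_2$. An element of $\Acris(\bar B)$ has a unique expansion $\sum a_I[t]^I$ with $I\in\mathbb N[1/p]^e$ and $a_I\in\Qbr$. Elements coming from $\Lambda^{\mathrm{pd}}$ have integral exponents, and those coming from $W(B^\perf)$ have integral coefficients. So the coordinates of $v_2$ in a basis of $M$ lie in $\Lambda[1/p]$.
\end{proof}

\subsection{The rigidity theorem}
The linearity assertion in the next theorem is essentially a special case of the rigidity theorem of Chai--Oort, see \cite[Theorem 7.1.1]{DvH}. The idea of separating variables with high powers of Frobenius, used in Step 2, is due to Chai \cite{Chai08}.

\begin{Thm}\label{Thm:Rigidity}
Suppose that $\hat Z$ is stable under some $\gamma\in\Aut(Y_k)$, so that $\gamma$ normalises $\fu$. If no eigenvalue of $\gamma$ on $\fu$ is a root of unity, then $\cW=\exp\tX(\fu)$ and $\dim\hat Z=\dim\XX(\fu)$.
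\end{Thm}

\begin{proof}
Let $R$ be the valuation ring of the Hahn series field $k((\varpi^{\R}))$, and put $\sW=\cW(R)$. The map $o$ is injective on $\cU(R)$ because $\Aut(Y_R)=\Aut(Y_k)$. Hence $\sW=o^{-1}(\hat Z(R))$. We call $w\in\sW$ \emph{generic} if $t_i(w)=\varpi^{a_i}$ for positive real numbers $a_i$ that are linearly independent over $\Q$. Evaluation at a generic point is injective on $\tilde B$.

Let $\delta$ be conjugation by $\pi$ on $\cU(R)$. It coincides with the action of the $q$-Frobenius of $R$, so $o(\delta u)=o(u)^q$ coordinate by coordinate. Thus $\sW$ is stable under $\delta^{\pm1}$. It is also stable under conjugation by $\gamma$, which we denote again by $\gamma$. Replacing $\gamma$ by a power, we may assume that $t\mapsto\gamma^t$ is analytic on $\Z_p$.

The nilpotent Lie $\Qp$-algebra $\tX(\fn)(R)$ is graded by the slopes $\lambda>0$ of $\XX(\fn)$. After enlarging $q$, each $q^\lambda$ is an integer, and $\delta$ acts in degree $\lambda$ as $q^\lambda\epsilon$ for an operator $\epsilon$ whose eigenvalues are units. We call a Lie subalgebra $\fl$ \emph{small} if it has finite dimension and is stable under $\delta$ and $\gamma$. A small subalgebra is graded, and $\epsilon^{m!}\to1$ on it. Since $\delta$ and $\gamma$ generate a finite-dimensional algebra, every finite subset lies in a small subalgebra. The map $o$ is continuous on the $p$-adic Lie group $\exp\fl$, because the elements close to $1$ are automorphisms of $Y$ modulo any given power of $\varpi$.

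\textbf{Step 1.} \emph{Let $S=\{u\in\cU(R):\sW u\subseteq\sW\}$. Then $\log S$ is a graded Lie $\Qp$-subalgebra.}

Let $\fl$ be small. Then $S\cap\exp\fl$ is a closed submonoid. It contains $u^{\Z_p}$ for each of its elements $u$, so it is a closed subgroup. Let $\fs$ be its Lie algebra. The groups $S\cap\exp\fl$ and $\exp\fs$ agree near $1$, they are stable under $\delta^{\pm1}$, and $\delta$ is a contraction. They are therefore equal. Note that $\fs$ is small, and that $S\subseteq\sW$ because $1\in\sW$.

\textbf{Step 2.} \emph{Let $w$ be generic and let $u_m\to u$ in $\exp\fl$. If $w\,\delta^{m!}(u_m)\in\sW$ for all large $m$, then $u\in S$.}

Let $f$ be one of $y_{e+1},\dots,y_N$. Its pullback under the action map $\cW\times\Dfm(Y)\to\Dfm(Y)$ is a series $P\in\tilde B[[y_1,\dots,y_N]]$. It is essential that only integral powers of the $y_i$ occur. Put $a=o(u)$, $a_m=o(u_m)$ and $Q=q^{m!}$. The hypothesis gives $P(w,a_m^Q)=0$.

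Fix $0<\varepsilon<1$. The ideal $J=\{h\in k[[y]]:|h(a)|\le\varepsilon\}$ contains a power of the maximal ideal, so it is generated by finitely many polynomials. Since $R$ has residue field $k$, there are polynomials $h_0,\dots,h_r$ forming a basis of $k[[y]]/J$ with
\[
|h_0(a)|>\dots>|h_r(a)|>\varepsilon .
\]
Write $P\equiv\sum_jP_jh_j$ modulo $J\tilde B[[y]]$, with $P_j\in\tilde B$. For large $m$, the $h_j$ and the generators of $J$ have coefficients in $\mathbb F_Q$, and $|a_m-a|\le\varepsilon$. Then
\[
\Big|\sum_jP_j(w)\,h_j(a)^Q\Big|\le\varepsilon^Q .
\]
If $j$ were the first index with $P_j(w)\neq0$, the left side would equal $|P_j(w)||h_j(a)|^Q$ for large $m$, which is impossible. So all $P_j(w)$ vanish, and $P_j=0$ because $w$ is generic. It follows that $|P(w',a)|\le\varepsilon$ for every $w'\in\sW$. As $\varepsilon$ is arbitrary, $f(o(w'u))=0$. Hence $w'u\in\sW$.

\textbf{Step 3.} \emph{Every generic $w$ lies in $S$.}

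By Lemma \ref{Lem:LocalMonodromy} there is a small $\fl\subseteq\tX(\fu)(R)$ containing $\log w$. No eigenvalue of $\gamma$ on $\fl$ is a root of unity. Let $\fs=\fl\cap\log S$ and choose a graded complement $\fc$. The map $(c,s)\mapsto\exp(c)\exp(s)$ is an isomorphism of varieties $\fc\times\fs\to\exp\fl$. We can therefore write
\[
w^{-1}\gamma^t(w)=\exp(c(t))\exp(s(t)),\qquad t\in\Z_p,
\]
where $c(t)=\sum_\lambda c_\lambda(t)$ is analytic and $c(0)=0$. Note that $w\exp(c(t))\in\sW S\subseteq\sW$.

Suppose that $c(t)$ does not vanish identically near $0$. Let $r>0$ be the minimum of the numbers $\operatorname{ord}_{t=0}(c_\lambda)/\lambda$, and put $\theta_m=q^{m!/r}$. Then
\[
\delta^{-m!}c(\theta_m)=\sum_\lambda q^{-m!\lambda}\epsilon^{-m!}c_\lambda(\theta_m)
\]
converges to the sum $c^*$ of the leading coefficients of those $c_\lambda$ that attain the minimum. This is a non-zero element of $\fc$. Step 2 shows that $c^*\in\fs$, a contradiction.

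Hence $w^{-1}\gamma^t(w)\in S$ for some positive integer $t$. Write $w=\exp(c)\exp(s)$ with $c\in\fc$ and $s\in\fs$. Then $\exp(-c)\exp(\gamma^tc)\in S$. If $c$ had a lowest non-zero component $c_\lambda$, we would get $(\gamma^t-1)c_\lambda\in\fs$. This is impossible, since $\gamma^t-1$ is invertible on $\fl/\fs$. So $c=0$.

\textbf{Step 4.} \emph{Conclusion.}

Let $w'\in\sW$. By Step 3, the series $P(w',t_1,\dots,t_e,0)\in R[[t_1,\dots,t_e]]$ vanishes at all generic points. A non-zero series has a single dominant monomial at $(\varpi^{a_i})$ for $(a_i)$ in a non-empty open set, so this series is zero. Hence $\sW=S$, and $\log\sW$ is a Lie $\Qp$-algebra.

A function on $\cW$ or on $\cW\times\cW$ that vanishes at all $R$-points is zero. Therefore $\mathcal L=\log\cW$ is a closed subgroup of $\tX(\fn)$, stable under $p^{-1}$ and under the bracket. Its intersection with $T_p\XX(\fn)$ is a closed subgroup scheme, so it is the limit of its images in the groups $\XX(\fn)[p^m]$. The Dieudonn\'e modules of these images are the images of one Dieudonn\'e submodule $\fa^+$ of the Dieudonn\'e module of $\XX(\fn)$. The intersection is thus the Tate module of the $p$-divisible group attached to $\fa^+$, and $\mathcal L=\tX(\fa)$ with $\fa=\fa^+[1/p]$. By \cite[Lemma 4.2.12]{DvH}, applied to the bracket $\fa\times\fa\to\fn/\fa$, the subspace $\fa$ is a Lie subalgebra. Lemma \ref{Lem:LocalMonodromy} now gives $\fa=\fu$.

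Finally, $e$ is the only degree in which $\tilde B$ has local cohomology with respect to an ideal of definition. It is therefore determined by the formal scheme $\cW\simeq\tX(\fu)$, and $e=\dim\XX(\fu)$.
\end{proof}

\section{Monodromy of Hecke-stable subvarieties}\label{Sec:Monodromy}
In this section we prove the continuous part of the conjecture for a convenient class of Hodge embeddings, which we call separating. The level $K_p$ is arbitrary.

\subsection{Separating embeddings}
Let $G_\tau$ run over the simple factors of $G^\ad_{\Qb}$, with Lie algebras $\fg_\tau$. They are of classical type. The Galois orbits on the indices $\tau$ correspond to the factors $G_i$.

\begin{Def}
The Hodge embedding is \emph{separating} if for every $\tau$ the representation $V_{\Qb}$ has an irreducible constituent $V_\tau$ on which $\fg^\der$ acts through a non-trivial minuscule representation of $\fg_\tau$. We then write $e_\tau\in E\otimes\Qb$ for the projector onto the $V_\tau$-isotypic part.
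\end{Def}

\begin{Lem}\label{Lem:Cover}
There are a morphism of Shimura data $(G',X')\to(G,X)$ that is an isomorphism on adjoint groups, and a symplectic representation $V'$ of $G'$, such that $V\oplus V'$ is a separating Hodge embedding of $(G',X')$.
\end{Lem}

\begin{proof}
The construction in \cite[Proposition 2.3.10]{Deligne} gives for each $i$ a datum $(G_i',X_i')$ with adjoint group $G_i$, lifting the adjoint datum, and a separating Hodge embedding $V_i$ of it. By real approximation we may assume that some $h\in X$ and $h_i\in X_i'$ have the same image in $G_i$. Consider the tuples $(g,(g_i))\in G\times\prod G'_i$ whose members have the same similitude factor, and for which $g$ and $g_i$ have the same image in $G_i$. Let $G'$ be the identity component of this group, let $X'$ be the class of $(h,(h_i))$, and put $V'=\bigoplus V_i$.
\end{proof}

\emph{For the rest of Section \ref{Sec:Monodromy} the Hodge embedding is separating.} This lets us compare realisations one factor at a time, as in the work of Noot \cite{Noot}. Let $x\in\Sh_K(k)$ and let $T\subseteq I_x$ be a maximal torus. An embedding $v\colon\Qb\to\Qb_\ell$, where $\ell=p$ is allowed, identifies the roots of $G_\tau$ with a subset $\Phi_\tau\subseteq X^*(T)$ by means of $j_\ell$.

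\begin{Lem}\label{Lem:Roots}
The set $\Phi_\tau$ does not depend on $v$. Two of its identifications with the roots of $G_\tau$ differ by an automorphism preserving the weights of $V_\tau$. Moreover $\sigma\Phi_\tau=\Phi_{\sigma\tau}$ for $\sigma\in\operatorname{Gal}(\Qb/\Q)$.
\end{Lem}

\begin{proof}
An element of $\End(A_x)\otimes\Qb$ has the same trace in every realisation. Applying this to $e_\tau t$ for $t\in T(\Qb)$, we see that the set of weights of $T$ on $V_\tau$ does not depend on $v$. Subtracting their mean gives the weights of $\fg_\tau$. These span the same space as $\Phi_\tau$, and the sum of their squares determines a Weyl-invariant metric on it.

The roots are exactly the differences of two weights that have the length of a root. Indeed, every root is such a difference. The converse holds in types $A$, $B$ and $D$ because a vector in the root lattice with the length of a root is a root, and in type $C$ because $V_\tau$ is the standard representation. This proves the first two assertions. The last one follows by comparing $v$ with $v\circ\sigma$.
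\end{proof}

\subsection{Global monodromy}\label{Sec:Global}
Let $Z$ be a smooth $H$-stable subvariety of a naive leaf. Let $Z_0$ be a connected component, with a model over a finite field. For $\ell\neq p$ let $\fm_\ell$ be the Lie algebra of the geometric $\ell$-adic monodromy group of $A$ over $Z_0$. Let $\fm_p$ be the Lie algebra of the monodromy group of the overconvergent isocrystal of $A$. All of these are semisimple subalgebras of $\fg^\der$ after extension of scalars. For $\ell=p$ this uses Kedlaya's full faithfulness theorem, see \cite[\S3.3]{vH}. We need two further facts about abelian schemes.

\begin{Thm}\label{Thm:Cited}
\textup{(1)} \textup{(\cite[Theorem 1.2.1]{DA20})} Let $e\in E\otimes\Qb$ be an idempotent. The dimension of the image of $\fm_\ell$ acting on the summand cut out by $v(e)$ is independent of $\ell$ and of $v\colon\Qb\to\Qb_\ell$, including $\ell=p$.

\textup{(2)} \textup{(\cite[Theorem 1.1.1]{DA23}, \cite[Theorem 3.4.4]{DvH})} For $x\in Z_0(k)$, the monodromy group of the isocrystal of $A$ over $\Spec\widehat{\mathcal O}_{Z_0,x}$ has Lie algebra $\fm_p\cap\fn$, where $\fn$ is attached to $A_x[p^\infty]$ as in Section \ref{Sec:Rigidity}.
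\end{Thm}

The next proof starts from Chai's observation that Hecke symmetries normalise monodromy, see \cite{Chai05} and \cite{vHX}.

\begin{Prop}\label{Prop:Monodromy}
For each $i$, either $\fm_\ell$ contains $\operatorname{Lie}G_i$ for all primes $\ell$, or the image of $\nu_x$ in $G_i$ is trivial for all $x\in Z_0(k)$.
\end{Prop}

\begin{proof}
Put $\ell=\ell_i$ and $\fh=\operatorname{Lie}\mathbf H_i$. Let $\tilde Z_0$ be a connected component of $\tilde Z$ above $Z_0$, and let $\Lambda$ be its stabiliser in the group $HK^p$. The geometric monodromy group is the compact open subgroup $\Lambda\cap K^p$ of $\Lambda$, so $\Lambda$ normalises $\fm_\ell$.

Since $Z$ has finitely many components, $\Lambda$ is cocompact in $HK^p$. If a vector in a representation of $G_{\Ql}$ is fixed up to sign by $\Lambda$, then its $\mathbf H_i(\Ql)$-orbit is bounded. A bounded polynomial is constant, so the vector is fixed by all unipotent subgroups of $\mathbf H_i$. As $\mathbf H_i$ is isotropic and almost simple, it is fixed by $\mathbf H_i$. This applies to a generator of the top exterior power of the semisimple algebra $\fm_\ell$. So $\mathbf H_i$ normalises $\fm_\ell$, and either $\fh\subseteq\fm_\ell$ or $\fm_\ell$ projects to zero in $\fh$.

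Suppose that $\fh\subseteq\fm_\ell$. By Theorem \ref{Thm:Cited}(1), applied to sums of the $e_\tau$, the dimension of the projection of the monodromy algebra to any partial sum of the $\fg_\tau$ is independent of $v$. The monodromy algebra contains $\fg_\tau$ exactly when omitting that factor lowers the dimension by $\dim\fg_\tau$. The set of such $\tau$ is therefore independent of $v$, and hence Galois stable. This gives the first alternative.

Now suppose that $\fm_\ell$ projects to zero in $\fh$. For $\tilde x\in\tilde Z(k)$ let $\theta(\tilde x)$ be the $\fh$-component of $r^{-1}\log\pi_x$, where $\pi_x\in G(\Ql)$ is the $p^r$-Frobenius. The arithmetic monodromy group modulo the geometric one is topologically generated by the Frobenius of the base field, so $\theta$ is constant on $\tilde Z_0(k)$. Since $\theta(\tilde xg)=\operatorname{Ad}(g^{-1})\theta(\tilde x)$, the constant is fixed by $\Lambda$. It is thus fixed by $\mathbf H_i$, and so it is zero.

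Choose a maximal torus $T\subseteq I_x$. It contains $\pi_x$. We have shown that, for some $\tau$ belonging to $G_i$, all $\alpha(\pi_x)$ with $\alpha\in\Phi_\tau$ are roots of unity. By Lemma \ref{Lem:Roots} the same holds for every $\tau$ belonging to $G_i$, and these are also the roots in the crystalline realisation. Taking $p$-adic valuations gives the second alternative.
\end{proof}

\subsection{Points with a regular Hecke symmetry}
Let $\mathcal I$ be the set of $i$ for which the first alternative holds, and put $G_{\mathcal I}=\prod_{i\in\mathcal I}G_i$. The use of auxiliary primes in the next proof follows the construction of generic tori by Prasad--Rapinchuk \cite{PrR}.

\begin{Lem}\label{Lem:Symmetry}
Every dense open subset of $Z_0$ contains a point $x$ with a maximal torus $T\subseteq I_x$ and an element $\gamma\in T(\Q)$ such that:
\begin{enumerate}
\item $\gamma$ preserves the polarisation and is an automorphism of $A_x[p^\infty]$;
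\item the image of $\gamma$ in $G(\afp)$ lies in $HK^p$;
\item $\alpha(\gamma)$ is not a root of unity for any root $\alpha$ of $G_{\mathcal I}$.
\end{enumerate}
\end{Lem}

\begin{proof}
We choose maximal tori $T_\ell\subseteq G_{\mathcal I,\Ql}$ for $\ell$ in a finite set $\Sigma$ of primes different from $p$. At the primes $\ell_i$ we take a maximally split torus. For each factor $G_\tau$ of $G_{\mathcal I}$ and each element $w$ of its Weyl group $\Omega_\tau$, we take a new prime at which $G$ is split, and an unramified torus on whose roots in $G_\tau$ Frobenius acts by $w$.

The arithmetic monodromy group has open image in each $G_{\mathcal I}(\Ql)$. It then has open image in the product over $\Sigma$, because a closed subgroup of a product of pro-$\ell$ groups for distinct $\ell$ is the product of its projections. The regular elements conjugate into $T_\ell(\Ql)$ form an open set that meets every open subgroup. By Chebotarev's theorem, the given open subset contains a point $x$ whose Frobenius lies in this set for all $\ell\in\Sigma$. By Theorem \ref{Thm:Tate}, there is then a maximal torus $T\subseteq I_x$ whose image in $G_{\mathcal I,\Ql}$ is conjugate to $T_\ell$ for all $\ell\in\Sigma$.

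Let $\Omega'\subseteq\Omega_\tau$ be the subgroup of those elements that are induced on $\Phi_\tau$ by the Galois group. We claim that $\Omega'=\Omega_\tau$. For every $w$, the group $\Omega'$ contains a conjugate of $w$ by an automorphism as in Lemma \ref{Lem:Roots}. In types $A$, $B$ and $C$ such an automorphism lies in $\pm\Omega_\tau$, and the claim follows because no proper subgroup of a finite group meets every conjugacy class. In type $D_m$ it is a signed permutation, where for $m=4$ we choose the coordinates in which $V_\tau$ is standard. The same argument shows that $\Omega'$ maps onto the symmetric group. It also contains a change of exactly two signs, so it is all of $\Omega_\tau$.

Let $T^1\subseteq T$ be the identity component of the stabiliser of the polarisation. For $i\in\mathcal I$ choose a non-trivial $\Q_{\ell_i}$-rational cocharacter $\chi_i$ of $\mathbf H_i$ that maps into $T$. Put $h=\prod_{i\in\mathcal I}\chi_i(\ell_i)\in T^1(\af)\cap H$. By the finiteness of class numbers, some positive power of $h$ equals $\gamma\kappa$, with $\gamma\in T^1(\Q)$ and $\kappa$ in a prescribed compact open subgroup of $T^1(\af)$. For a small enough subgroup this gives (1) and (2).

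Let $\alpha$ be a root of $G_i$, and fix an embedding $v$ above $\ell_i$. There is a $\tau$ belonging to $G_i$ such that $\chi_i$ is non-trivial in $G_\tau$. The Galois conjugates of $\alpha$ include an $\Omega_\tau$-orbit in $\Phi_\tau$, and this orbit has the same span as $\Phi_\tau$. So some conjugate $\alpha'$ satisfies $\langle\alpha',\chi_i\rangle\neq0$. Then $\alpha'(\gamma)$ is not a $v$-adic unit, which proves (3).
\end{proof}

\subsection{The continuous part}

\begin{Thm}\label{Thm:Continuous}
Suppose that the Hodge embedding is separating. Then every closed $H$-stable subset $Z$ of a naive leaf $L$ is open in $L$.
\end{Thm}

\begin{proof}
We first show that each irreducible component of $Z$ has dimension $\langle2\rho,\nu\rangle$, where $\nu$ is its Newton cocharacter. For this we may replace $Z$ by the smooth locus of the union of its components of a given dimension. Let $Z_0$ be a component, and let $Z'\subseteq\mathcal A_{g,k}$ be the closure of the image of $Z$. The map $Z\to Z'$ is quasi-finite. So for $x$ in a dense open subset of $Z_0$, the variety $Z'$ is smooth at the image $x'$ of $x$, and the complete local rings at $x$ and $x'$ have the same perfection. Choose $x$ in this subset, together with $T$ and $\gamma$, as in Lemma \ref{Lem:Symmetry}.

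Put $Y=A_x[p^\infty]$. By the Serre--Tate theorem, the completion $\hat Z$ of $Z'$ at $x'$ is a formal subscheme of $\Dfm(Y)$ as in Section \ref{Sec:Rigidity}. It is stable under $\gamma$, by the argument of Chai's local stabiliser principle. Indeed, the image of $\gamma$ in $HK^p$ preserves $\tilde Z$. It fixes the image of $\tilde x$ in the Siegel tower, and acts on the formal neighbourhood of that point through its action on $Y$. Now $\hat Z$ is the scheme-theoretic image of the completion of $\tilde Z$ at $\tilde x$, and all of $\tilde Z$ maps to $Z'$. So $\gamma$ preserves $\hat Z$.

Let $B=\widehat{\mathcal O}_{Z',x'}$. We have $B\subseteq\widehat{\mathcal O}_{Z,x}\subseteq B^{1/p^m}$ for some $m$. The three unipotent monodromy groups are nested, and the outer two have the same dimension because of the Frobenius structure. They are therefore equal. Theorem \ref{Thm:Cited}(2) and Proposition \ref{Prop:Monodromy} give
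\[
\fu=\fm_p\cap\fn=\fg\cap\fn .
\]
This is a sum of root spaces for $T$ in $G_{\mathcal I}$, so no eigenvalue of $\gamma$ on it is a root of unity. By Theorem \ref{Thm:Rigidity}, the dimension of $Z_0$ is that of $\XX(\fg\cap\fn)$. This is the sum of its slopes, which is $\langle2\rho,\nu_x\rangle$.

The same formula applies to $L$ itself. Hence every closed $H$-stable subset of $L$ is a union of irreducible components of $L$. The intersection of the original $Z$ with the closure of $L\setminus Z$ is such a subset, and it is nowhere dense. It is therefore empty.
\end{proof}

\section{The basic locus}\label{Sec:Basic}
In this section we show that $H$ has dense orbits on the fibres of $\HT$ above basic points, one connected component of $\cS$ at a time. We use the notation of Section \ref{Sec:Igusa}, for some parahoric level and for a basic $b$.

\subsection{Uniformisation}
The following is the uniformisation of the basic locus. It goes back to Rapoport--Zink \cite{RZ}, and a recent general treatment is due to Shen--Wu \cite{ShenWu}. We include a proof, along the lines of \cite[\S4.4]{Kisin} and \cite[Proposition 5.2.2]{HZZ}, to make it clear that nothing is assumed about $p$.

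\begin{Prop}\label{Prop:Basic}
Let $\xi\in\Ig^b(k)$ lie above $x$, and put $I=I_x$. There is an inner twisting $\psi\colon I_{\Qb}\to G_{\Qb}$ that is conjugate to $j_\ell$ for every prime $\ell$. Moreover $I(\af)=\mathbb G_b$ and $\Ig^b(k)=I(\Q)\backslash I(\af)$.
\end{Prop}

\begin{proof}
The image of $\pi_x$ in $(I/Z_G)(\Q)$ is bounded at every place. At $p$ this holds because $\nu_b$ is central. The image thus has finite order, and Theorem \ref{Thm:Tate} gives $I(\af)=\mathbb G_b$.

Choose a maximal torus $T\subseteq I$ that is elliptic at $p$, and a cocharacter $\lambda$ of $T$ whose filtration is a point of $\mathcal F$. This point is admissible. Indeed, under the equivalence between $G$-bundles and $J_b$-bundles, the corresponding modification is induced from the elliptic torus $T$, so it is semistable. Let $m\in\cM_b(\Cp)$ lie above it and put $z=\Theta(\xi,m)$.

Modulo $p$, the abelian scheme $A_z$ is isogenous to $A_x$, and its Hodge filtration is stable under $T$. By the theorems of Serre--Tate and Grothendieck--Messing, $T$ acts on $A_z$ up to isogeny. Write $z=[h,g]$ with $h\in X$. The action on Betti homology preserves the tensors, so it gives an embedding $\iota\colon T\to G$ over $\Q$. As $h$ centralises $\iota(T)$, we have $h=\iota\circ h_T$. Here $h_T$ is determined by $\lambda$, since $\lambda$ splits the Hodge filtration.

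The comparison isomorphisms show that $j_\ell|_T$ is conjugate to $\iota$ for every $\ell$. Since $j_\ell$ is an isomorphism, $\iota$ is a Galois-equivariant isomorphism of root data. It therefore extends to an inner twisting $\psi$, which is conjugate to every $j_\ell$.

By Theorem \ref{Thm:Igusa}(1), it remains to show that every $x'\in C(k)$ is isogenous to $x$. The inner twists $I$ and $I_{x'}$ of $G$ are isomorphic at all finite places. They are also isomorphic over $\R$, where both are compact modulo the centre. By the Hasse principle for adjoint groups they are isomorphic as inner twists. Transport $(T,\lambda)$ to $I_{x'}$ and repeat the construction. We get a point $z'=[h',g']$ and an embedding $\iota'\colon T\to G$ that is $G(\Qb)$-conjugate to $\iota$, with $h'=\iota'\circ h_T$.

The elements of $G$ that conjugate $\iota$ to $\iota'$ form a $T$-torsor $P$. It lies in the vector space of morphisms of Hodge structures $(V,h)\to(V,h')$, and it preserves the tensors. After reduction, the $I$-torsor $P\times^TI$ therefore consists of tensor-preserving quasi-isogenies $A_x\to A_{x'}$. We show that this torsor is trivial.

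The class of $P$ dies in $H^1(\Q,G)$, hence in $H^1_\ab(\Q,G)=H^1_\ab(\Q,I)$. Next, $P$ has a real point. To see this, conjugate by $G(\R)$ so that $h=h'$. Then $P_\R$ lies in the centraliser of $h$, which is connected and compact modulo the centre. In such a group, two embeddings of a maximal torus that are conjugate over $\mathbb C$ are conjugate over $\R$. Finally, the map $H^1(\Q,I)\to H^1_\ab(\Q,I)\times H^1(\R,I)$ is injective by \cite[Theorem 5.12]{Borovoi}.
\end{proof}

\subsection{Strong approximation}

\begin{Cor}\label{Cor:Minimal}
Let $\zeta,\zeta'\in\cS^\circ$ lie on the same connected component of $\cS$ and above the same basic point of $\Fl$. Then $\zeta'$ lies in the closure of $\zeta H$.
\end{Cor}

\begin{proof}
By Proposition \ref{Prop:Basic} the leaf $C$ is finite, so $\Ig^b$ is a profinite set. Represent $\zeta$ and $\zeta'$ by $F$-points with the same period in $\Fl(F)$. By Theorem \ref{Thm:Igusa}(2) they are $\Theta(\xi,m)$ and $\Theta(\xi g,m)$, for some $m\in\cM_b(F)$ and $g\in I(\af)$. It suffices to show that $g$ lies in the closed subgroup $\overline{I(\Q)H}$.

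By strong approximation \cite[Theorem 7.12]{PlR}, this subgroup contains the image of $I^\ssc(\af)$. Here we use that $H$ contains a non-compact local factor of each $\Q$-simple factor of $I^\ssc$. We may therefore work in
\[
I(\af)/I^\ssc(\af)=G(\af)/G^\ssc(\af).
\]
By Lemma \ref{Lem:Components}, the image of $g$ lies in the closure of the image of $G(\Q)_+$. So it is enough to lift to $I(\Q)$ the class in $H^0_\ab(\Q,G)$ of any element of $G(\Q)_+$. The obstruction lies in $H^1(\Q,I^\ssc)$. It vanishes over $\R$, because $G(\R)_+=Z_G(\R)G^\ssc(\R)$. It then vanishes by the Hasse principle.
\end{proof}

\section{Fibres of the Hodge--Tate period map}\label{Sec:Fibres}
In this section we prove Theorem \ref{Thm:Fibres}. The tool is a maximum principle that relates an arbitrary fibre of $\HT$ to nearby basic fibres.

\subsection{A maximum principle}
Let $y\in\Fl(\Cp)$. Choose affine coordinates $t_1,t_2,\dots$ centred at $y$ on a standard chart of the Grassmannian, such that the $t_j$ with $j>d$ vanish to second order on $\Fl$ at $y$. For small $r\in|\Cp^\times|$, the set
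\[
\BB_r=\Fl\cap\{|t_j|\le r\text{ for all }j\}
\]
is a closed polydisc with coordinates $t_1,\dots,t_d$. Let $\eta_r$ be its Gauss point.

\begin{Lem}\label{Lem:Maximum}
Let $r$ be small. Then $\HT^{-1}(\eta_r)\subseteq\cS$. Moreover, let $f$ be an analytic function of finite level on $\HT^{-1}(\BB_r)$, and let $z$ be a point of this set. Then the connected component of $\cS^*$ through $z$ contains a point $\zeta$ above $\eta_r$ with $|f(\zeta)|\ge|f(z)|$.
\end{Lem}

\begin{proof}
Fix a small $r^+>r$. Choose functions $t_j'$ of some finite level $K'$, on the affinoid domain above the chart, with $|t_j'-t_j|<r$. Put
\[
\cV^+=\{|t_j'|\le r^+\text{ for all }j\},\qquad\cV=\cV^+\cap\{|t_j'|\le r\text{ for }j\le d\}.
\]
These are affinoid domains in $\bSh^*_{K',\Cp}$, and their inverse images in $\cS^*$ are $\HT^{-1}(\BB_{r^+})$ and $\HT^{-1}(\BB_r)$.

The set $\BB_r$ lies in the topological interior of $\BB_{r^+}$ in $\Fl$. The projection from $\cS^*$ to level $K'$ is closed and surjective, so $\cV$ lies in the topological interior of $\cV^+$. As $\bSh^*_{K'}$ is proper, $\cV$ is disjoint from the boundary of $\cV^+$ over $\Cp$. It is then disjoint from the relative boundary of the morphism $t'=(t_1',\dots,t_d')\colon\cV^+\to\BB_{r^+}$. So the base change $t'\colon\cV\to\BB_r$ is a morphism of affinoids without boundary. Such a morphism is finite, see \cite[\S2.5]{Berkovich}.

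The Gauss point is characterised by the algebraic independence of the residues of the rescaled coordinates. This condition is the same for $t'$ as for $t$. Hence $\HT^{-1}(\eta_r)$ is the inverse image of $t'^{-1}(\eta_r)$. The boundary of the minimal compactification has dimension less than $d$, so it does not meet $t'^{-1}(\eta_r)$. This proves the first assertion.

We may assume that $f$ has level $K'$. The intersection of $\cV$ with the component of $\bSh^*_{K',\Cp}$ through $z$ has pure dimension $d$ and is finite over $\BB_r$. Its Shilov boundary therefore lies above $\eta_r$, and $|f|$ attains its maximum there. The same holds at every smaller level, and we obtain $\zeta$ by compactness.
\end{proof}

\begin{Lem}\label{Lem:Gauss}
The point $\eta_r$ is basic, and $\HT^{-1}(\eta_r)\subseteq\cS^\circ$.
\end{Lem}

\begin{proof}
The first assertion is the dimension count of \cite[Proposition 4.2.23]{CS}. Suppose that $\eta_r\in\Fl^{[b]}$. The residue field of $\mathscr H(\eta_r)$ has transcendence degree $d$ over $k$. The geometric fibre of $\cM_b$ above $\eta_r$ is a $\tilde G_b$-torsor, so it contains a perfectoid polydisc of dimension $\langle2\rho,\nu_b\rangle$, see \cite[\S III.5]{FS}. Thus $\cM_b$ has a point of residual transcendence degree $d+\langle2\rho,\nu_b\rangle$. As $\cM_b$ is pro-\'etale over the $d$-dimensional variety $\mathcal F$, the element $b$ is basic.

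Let $\zeta\in\cS(F)$ lie above $\eta_r$, and let $M$ be the rational cocharacter group of the toric part of the semistable reduction of $A_\zeta$. It is an $E$-module. The subspace $M\otimes\Qp(1)\subseteq V_{\Qp}$ lies in the Hodge--Tate filtration of $\zeta$. Since $\eta_r$ is Zariski dense in $\Fl$, this subspace lies in the intersection of all Lagrangians parametrised by $\Fl$. That intersection is a sum of isotypic components of $V_{\Cp}$, so it is the image of an idempotent $e\in E\otimes\Cp$.

Suppose that $M\neq0$, and choose a primitive idempotent $e'\in E$ with $e'M\neq0$. Then $e'M\otimes\Cp$ is a non-zero free module over $e'E\otimes\Cp$ that is killed by $1-e$. Hence $e'=ee'$. So $e'V$ is a non-zero rational Hodge structure of weight $-1$ with a single Hodge type, which is absurd.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:Fibres}}

\subsubsection{Reduction to the separating case}
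Let $(G',X')$ be as in Lemma \ref{Lem:Cover}. Translating by an element of $G(\af)$ conjugates $K$ and changes the lattice in $V$, and it does not affect the statement. We may therefore assume that the component through $z$ and $z'$ is the image of a component for $G'$. Lift both points to that component. The lifts have good reduction and the same period.

Choose a self-dual lattice in $V'$ and a small level $K'$ that stabilises it and maps into $K$. The map $\mathcal A_g\times\mathcal A_{g'}\to\mathcal A_{g+g'}$ is finite, so there is a morphism $\mathscr S_{K'}\to\mathscr S_K$. It sends $H$-orbits onto $H$-orbits. It is thus enough to treat $G'$, and we assume from now on that the Hodge embedding is separating.

\subsubsection{A partition of the fibre}
Let $y$ be the common period and put $\cS_y^\circ=\cS^\circ\cap\HT^{-1}(y)$. By \cite[Theorem B]{SW}, a $p$-divisible group over $\mathcal O_F$ is determined by its Tate module and its Hodge--Tate filtration. So at every $F$-point of $\cS^\circ_y$, the $p$-divisible group with its trivialised Tate module is a base change of the one at $z$. In particular $\spe(\cS^\circ_y)$ lies in a single naive leaf $L$.

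Let $Z$ be the closure in $L$ of the $H$-orbit of $\spe(z)$. By symmetry it suffices to prove that $\spe(z')\in Z$. Suppose that this is false. By Theorem \ref{Thm:Continuous}, the set $Z'=L\setminus Z$ is also closed in $L$. The inverse images of $Z$ and $Z'$ give a partition
\[
\cS_y^\circ=Q\sqcup Q',\qquad z\in Q,\quad z'\in Q',
\]
into $H$-stable subsets that are open in $\cS^\circ_y$, and hence compact.

\subsubsection{Functions that distinguish the pieces}
Let $\mathscr S_K^*$ be the normalisation in $\bSh_K$ of the minimal compactification of $\mathcal A_g$. It is projective and $\omega$ is ample on it. For large $m$ there is thus a section $s$ of $\omega^m$ over $\mathscr S_K^*\otimes\mathcal O_{\Cp}$ whose reduction vanishes on $Z'$ but not at $\spe(z)$. For the norm given by the integral structure of $\omega$, we have $\|s(z)\|=1$ and $\|s\|<1$ on $Q'$.

Let $e$ be the pullback of a generator of the Pl\"ucker bundle on the chart containing $y$. At a point of good reduction, $\|e\|$ depends only on the $p$-divisible group with its trivialised Tate module. So $\|e\|$ is constant on $\cS_y^\circ$. Choose a section $e'$ of finite level with $|e'/e-1|<1$, and put $f=s/e'^m$. This is a function of finite level with
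\[
|f|<|f(z)|\quad\text{on }Q'.
\]
In the same way we find a function $f'$ with $|f'|<|f'(z')|$ on $Q$.

\subsubsection{End of the proof}
Choose disjoint open neighbourhoods $O$ of $Q$ and $O'$ of $Q'$ in $\cS^\circ$, so small that $|f|<|f(z)|$ on $O'$ and $|f'|<|f'(z')|$ on $O$. Let $\Xi$ be a compact symmetric generating set of $H$ containing $1$. The points $\zeta$ with $\zeta\Xi\subseteq O$ form an open neighbourhood $O_1$ of $Q$, and we define $O_1'$ similarly. By compactness,
\[
\cS^\circ\cap\HT^{-1}(\BB_r)\subseteq O_1\cup O_1'
\]
for small $r$. The left side is $H$-stable, so $O$ and $O'$ cut it into two $H$-stable open and closed subsets.

By Lemma \ref{Lem:Maximum}, the component through $z$ and $z'$ contains points $\zeta$ and $\zeta'$ above $\eta_r$ with $|f(\zeta)|\ge|f(z)|$ and $|f'(\zeta')|\ge|f'(z')|$. They have good reduction by Lemma \ref{Lem:Gauss}. Hence $\zeta\in O$ and $\zeta'\in O'$, and $\zeta'$ is not in the closure of $\zeta H$. Since $\eta_r$ is basic, this contradicts Corollary \ref{Cor:Minimal}. \qed

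\section{Proof of the main theorem and some variants}\label{Sec:Final}

\subsection{Proof of Theorem \ref{Thm:Main}}
Choose $m_0$ as in Theorem \ref{Thm:Igusa}(3). The group $\Gamma_b$ contains an open subgroup of $Z_G(\Qp)$, so it has open image in $G(\Qp)^\ab$. Thus $\pi_0/\Gamma_bK^p$ is finite and discrete. By Lemma \ref{Lem:Components}, the map $c_{m_0}$ descends along the torsor $\Ig^b$ to a locally constant surjection
\[
c\colon C\to\pi_0/\Gamma_bK^p
\]
that is compatible with the prime-to-$p$ Hecke operators. The group $H$ acts trivially on $\pi_0$, so the fibres of $c$ are closed and $H$-stable.

Suppose that $c(x)=c(x')$. Then $x$ and $x'$ have lifts $\xi,\xi'\in\Ig^b(k)$ with $c_{m_0}(\xi)=c_{m_0}(\xi')$. The points $\Theta(\xi,m_0)$ and $\Theta(\xi',m_0)$ lie on the same component, have the same period, and reduce to $x$ and $x'$. By Theorem \ref{Thm:Fibres}, the point $x'$ lies in the closure of the $H$-orbit of $x$. \qed

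\subsection{Proof of Theorem \ref{Thm:Consequences}}
By Theorem \ref{Thm:Main}, the closure of any $H$-stable subset $P\subseteq C(k)$ is $c^{-1}(c(P))$. Taking all $\ell_i$ equal to $\ell$ gives (2).

The closures of the prime-to-$p$ Hecke orbits are the inverse images of the $G(\afp)$-orbits in $\pi_0/\Gamma_bK^p$. These orbits form a torsor under the quotient of $G(\Qp)^\ab$ by the images of $G(\Q)_+$ and $\Gamma_b$. The groups $G(\Q)_+$ and $G(\Q)$ have the same closure in $G(\Qp)$, because the real place does not contribute to the defect of weak approximation \cite[Corollaire 3.5]{Sansuc}. Since $\Gamma_b$ has open image, the quotient is the cokernel of $\Gamma_b\to\Delta_p(G)$. This proves (1).

For (3), take an isogeny class and any central leaf $C$ in its Newton stratum. By Theorem \ref{Thm:Igusa}(1), their intersection $P$ is the image of a $\mathbb G_b$-orbit in $\Ig^b(k)$. By Lemma \ref{Lem:Components}, the map $c$ is surjective on $P$. So $P$ is dense in $C$. The Newton stratum is the union of its central leaves, and (3) follows. \qed

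\subsection{Shimura varieties of abelian type}
Now let $(G,X)$ be of abelian type and let $K_p=\mathcal G(\Z_p)$ be parahoric. The Hodge--Tate period map exists in this generality and is compatible with passage to the adjoint datum, see \cite[\S4]{Kim}. We consider integral models $\mathscr S_K$ with the following two properties.
\begin{itemize}
\item[(A1)] They are canonical in the sense of Pappas--Rapoport. In particular they carry a $\mathcal G^c$-shtuka, where $G^c$ is a quotient of $G$ by a central torus. The shtuka defines the central leaves, and the formal neighbourhood of a point, together with its shtuka, depends only on the leaf of the point.
\item[(A2)] Up to translation by $G(\af)$, each geometric component of $\bSh_K$ is covered by a component of a Shimura variety of Hodge type with parahoric level, through a central isogeny of derived groups. This covering extends to a finite morphism between the closures of the two components in the canonical models.
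\end{itemize}
For $p>2$, the models of Kisin--Pappas--Zhou \cite{KPZ} satisfy (A2) by construction and (A1) by Daniels--Youcis \cite{DY}. The proof below does not use that $p$ is odd.

\begin{Thm}\label{Thm:Abelian}
Assume \textup{(A1)} and \textup{(A2)}, and let $C$ be a central leaf. The closure in $C$ of every $H$-orbit is a union of connected components of $C$. If $K_p$ is hyperspecial, then every prime-to-$p$ Hecke orbit in $C$ is Zariski dense in $C$.
\end{Thm}

\begin{proof}
At infinite level, the coverings in (A2) are surjective, $G^\ssc(\af)$-equivariant and compatible with periods. Points that extend to the integral model lift to points of good reduction, by finiteness. So Theorem \ref{Thm:Fibres} holds for $\mathscr S_K$.

We first show that two closures of $H$-orbits in $C$ are equal or disjoint. Let $x'\in C(k)$ lie in the closure of the orbit of $x\in C(k)$. By finiteness, these points are the images of points $x_1'$ and $x_1$ of Hodge type, with $x_1'$ in the closure of the orbit of $x_1$. The adjoint Newton cocharacter can be read off from the period of a lift, so $x_1$ and $x_1'$ lie in the same Newton stratum. They then lie in the same leaf, since leaves are closed in Newton strata. By Theorem \ref{Thm:Main} their orbits have the same closure. The same follows for $x$ and $x'$.

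By (A1), the points of $C(k)$ have lifts to $\Cp$-points with isomorphic shtukas. The periods of these lifts lie in one $\mathcal G^c(\Z_p)$-orbit. The image of $K_p$ has finite index in $\mathcal G^c(\Z_p)$, so we can choose the lifts at infinite level with periods in a finite set. The group $K^p(K_p\cap Z_G(\Qp))$ has finitely many orbits on $\pi_0$, and it changes neither periods nor reductions. By Theorem \ref{Thm:Fibres}, there are only finitely many closures of $H$-orbits in $C$. As they are disjoint, they are open.

If $K_p$ is hyperspecial, then it maps onto $\mathcal G^c(\Z_p)$ by Lang's theorem, so a single period suffices. Moreover $\Delta_p(G)$ is trivial, so $G(\afp)(K_p\cap Z_G(\Qp))$ acts transitively on $\pi_0$. By Theorem \ref{Thm:Fibres}, all prime-to-$p$ Hecke orbits in $C$ have the same closure, and this closure is $C$.
\end{proof}

\end{document}
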